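\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[all]{xy}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{restated}{Proposition 3.2}

\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\cost}{cost}
\renewcommand{\epsilon}{\varepsilon}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\FF{\mathcal{F}}
\def\avg{\delta^{\mathrm{avg}}}

\begin{document}

\title{The area needed to fill a random loop}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the least area of a disc spanning a random closed walk of
length $n$ in $\Z^d$, $d\ge 2$, is asymptotic to a positive constant times
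$n\log n$. This determines the growth of Gromov's averaged Dehn function
for these groups. We obtain an almost sure version for L\'evy's dyadic
approximations to Brownian motion, and we find the order of the averaged
Dehn function of every nilpotent group whose Dehn function is a power
$n^\alpha$ with $\alpha\ge2$. The lower bound comes from counting
non-crossing matchings.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we find the size of the smallest disc that spans a long
random loop. For lattice loops this is the problem of determining the
averaged Dehn function of $\Z^d$, which goes back to Gromov \cite{Gromov}.

Several notions of area must first be distinguished. The \emph{signed
area} of a closed planar polygon is the integral of its winding number.
L\'evy \cite{Levy40,Levy51} showed that the signed areas of the dyadic
polygons inscribed in a Brownian path converge, and found the law of the
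limit; Levin and Wildon \cite{LW} computed its moments by counting
matchings of words. The convergence depends on cancellation, since the
winding number of the Brownian path is not integrable. Part of this
cancellation is removed by integrating the absolute value of the winding
number. However, the commutator of two loops has winding number zero
everywhere, and in general cannot be contracted without sweeping out any
area. The following definition allows no cancellation.

\begin{definition}\label{def:fill}
Let $P=(p_0,\ldots,p_n)$ be a polygonal path in $\R^d$, closed up by the
segment from $p_n$ to $p_0$. A \emph{spanning disc} is a map
$u=(u_1,\ldots,u_d):D\to\R^d$, where $D$ is a triangulated disc, $u$ is
affine on each triangle, and $u|_{\partial D}$ runs once around the closed
polygon, pauses being allowed. We put
\[ \area(u)=\sum_{i<j}\int_D |du_i\wedge du_j|,\qquad
   \Fill(P)=\inf_u\,\area(u). \]
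\end{definition}

When $d=2$, $\area(u)$ is the ordinary area of the image, counted with
multiplicity. Each of L\'evy's dyadic polygons is obtained from the one
before by attaching triangles, and every generation of triangles has the
same mean total area. Our first theorem shows that no spanning disc improves
on this construction by more than a constant factor, even in the plane,
where the triangles overlap heavily.

\begin{theorem}\label{thm:BM}
For each $d\ge2$ there is a constant $\kappa_d\in(0,\infty)$ such that a
standard Brownian motion $B$ in $\R^d$ satisfies
\[ \lim_{k\to\infty}
\frac{\Fill\bigl(B_{i2^{-k}}:0\le i\le 2^k\bigr)}{\log 2^k}=\kappa_d \]
almost surely and in $L^1$.
\end{theorem}

We now turn to groups. Fix a finite presentation of a group $\Gamma$. A
\emph{loop} is a word in the generators and their inverses that represents
the identity. Its area, $\Area(w)$, is the least $N$ such that $w$ is freely
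equal to a product of $N$ conjugates of relators and their inverses. The
\emph{Dehn function} $\delta(n)$ is the greatest area of a loop of length
at most $n$.

\begin{definition}
For even $n$, let $w_n$ be chosen uniformly from the loops of length $n$.
The \emph{averaged Dehn function} is $\avg(n)=\E\Area(w_n)$.
\end{definition}

We give $\Z^d$ its standard presentation, with relators $[x_i,x_j]$. Then
$w_n$ is a simple random walk conditioned to return to its starting point.

\begin{theorem}\label{thm:Zd}
Let $\Gamma=\Z^d$ with $d\ge2$. As $n\to\infty$ through even values,
\[ \frac{\Area(w_n)}{n\log n}\longrightarrow\frac{\kappa_d}{d}
\quad\text{in $L^1$}. \]
In particular $\avg(n)\sim(\kappa_d/d)\,n\log n$.
\end{theorem}

We write $f\asymp g$ if $f(n)/g(n)$ lies between positive constants for all
large $n$.

\begin{theorem}\label{thm:nil}
Let $\Gamma$ be a finitely generated nilpotent group that is not virtually
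cyclic, with any finite presentation.
\begin{itemize}
\item[(i)] There is $c>0$ such that $\Area(w_n)\ge c\,n\log n$ with
probability tending to~$1$.
\item[(ii)] If $\delta(n)\asymp n^2$ then $\avg(n)\asymp n\log n$.
\item[(iii)] If $\delta(n)\asymp n^\alpha$ with $\alpha>2$ then
$\avg(n)\asymp n^{\alpha/2}$.
\end{itemize}
\end{theorem}

Gromov suggested that $\avg$ should often be much smaller than $\delta$.
For free abelian groups this was confirmed by Kukina and Roman'kov
\cite{KR}, and Bogopolski and Ventura \cite{BV} obtained the bound
$O(n\log^2n)$. Young \cite{Young} proved the upper bounds in (ii) and (iii)
by dyadic subdivision, and used central extensions to show that the bound
in (iii) is sharp for certain groups, including the non-abelian free
nilpotent groups. Schapira and Young \cite{SY} showed that the integral of
the absolute winding number of a planar walk has mean of order
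$n\log\log n$. Thus for $\Z^d$
\[ c\,n\log\log n\le\avg(n)\le C\,n\log n, \]
and to our knowledge these were the best bounds available.

Theorem~\ref{thm:Zd} closes this gap. It shows that the three areas
described above have three different orders of magnitude in mean, namely
$n$, $n\log\log n$ and $n\log n$. Theorem~\ref{thm:nil} shows that Young's
bounds are sharp whenever the Dehn function is a power. It applies, for
example, to the higher Heisenberg groups, whose Dehn function is quadratic
\cite{Allcock}, and to the groups of \cite{LPT}, whose Dehn function is not
detected by central extensions. We do not determine the value of
$\kappa_d$.

\section{Outline}

The main work lies in the following estimate for walks in the plane.

\begin{theorem}\label{thm:key}
Let $S$ be a random walk on $\Z^2$ started at $0$, whose steps are bounded
and have mean zero and non-singular covariance. For each $\beta\in(0,1)$
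there is $c>0$ such that, for all large $n$,
\[ \P\bigl(S_n=0\ \text{and}\ \Fill(S_0,\ldots,S_n)\le c\,n\log n\bigr)
\le\exp(-n^\beta). \]
\end{theorem}

In \S3 we use subadditivity to prove that the limits in
Theorems~\ref{thm:BM} and~\ref{thm:Zd} exist. Theorem~\ref{thm:key} then
shows that they are positive.

In \S4 we slice an arbitrary spanning disc along the level lines of its
first coordinate. Each line joins two times, and we sort the area of the
disc according to the difference between them. We also show that, for each
$r$, the disc induces a non-crossing matching of the word that records the
horizontal motion of the loop in units of $r$. Wherever two consecutive
letters are matched, a piece of the loop must be filled on its own. This
typically costs area of order $r^2$, at time differences of order $r^2$.

In \S5 we show that \emph{every} non-crossing matching of a random word
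has a positive proportion of consecutive pairs. The word has length of
order $n/r^2$, so each scale $r$ contributes area of order $n$, and
Theorem~\ref{thm:key} follows on summing over scales.
Theorem~\ref{thm:nil} is proved in \S6. Throughout, $c$ and $C$ denote
positive constants that may change from line to line.

\section{The filling area of Brownian motion and of random walks}

Our aim here is to deduce Theorems~\ref{thm:BM} and~\ref{thm:Zd} from
Theorem~\ref{thm:key}. A piecewise linear change in the parametrisation of
the boundary can be made by attaching a collar of zero area. We may
therefore glue two discs along any polygonal path that they share.

\begin{lemma}\label{lem:glue}
Let $P=(p_0,\ldots,p_n)$.
\begin{itemize}
\item[(i)] If $0=n_0<\ldots<n_m=n$ then
\[ \bigl|\Fill(P)-\Fill(p_{n_0},\ldots,p_{n_m})\bigr|\le
\sum_{i=1}^m\Fill(p_j: n_{i-1}\le j\le n_i). \]
\item[(ii)] If $P'=(p'_0,\ldots,p'_n)$ has perimeter $\Lambda$ and
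$|p_i-p'_i|\le\Delta$ for all $i$, then
$|\Fill(P)-\Fill(P')|\le C\Delta\bigl(\Lambda+(n+1)\Delta\bigr)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), a disc spanning the $i$th piece can be glued along its closing
segment to a disc spanning the coarse polygon. It can equally be glued
along the piece itself to a disc spanning $P$. For (ii), join $P$ to $P'$
by a ring of $2(n+1)$ triangles, two for each side of $P'$. Each has one
side of length at most $\Delta$, and diameter exceeding the corresponding
side of $P'$ by at most $2\Delta$.
\end{proof}

The next result compares the two definitions of area given in \S1. Its
proof is a standard argument, which we defer to the appendix.

\begin{proposition}\label{prop:words}
If $w$ is a loop in $\Z^d$ then $\Area(w)=\Fill(w)$. If $\Gamma$ is
finitely presented and $\phi:\Gamma\to\Z^d$ is a homomorphism, then
$\Fill(\phi(w))\le C\Area(w)$ for all loops $w$ in $\Gamma$.
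\end{proposition}

Here a word is identified with the sequence of group elements represented
by its prefixes.

Now let $B$ be a Brownian motion in $\R^d$ with non-singular covariance
matrix $\Sigma$, and put $F_k=\Fill(B_{i2^{-k}}:0\le i\le2^k)$.

\begin{proposition}\label{prop:BM}
There is a constant $\kappa(\Sigma)\in[0,\infty)$ such that
$F_k/\log2^k\to\kappa(\Sigma)$ almost surely and in $L^1$.
\end{proposition}

\begin{proof}
Cut the polygon with $2^{k+l}$ steps into $2^k$ pieces of $2^l$ steps, and
let $F_{k,l}$ be the sum of their filling areas. By scaling, $F_{k,l}$ is
the average of $2^k$ independent copies of $F_l$. By
Lemma~\ref{lem:glue},
\begin{equation}\label{eq:sub}
F_{k+l}\le F_k+F_{k,l}.
\end{equation}
In particular $F_l\le\sum_{j<l}F_{j,1}$, so $\E F_l^2\le Cl^2$. The
sequence $f(k)=\E F_k$ is subadditive, so $f(k)/k$ has a finite limit
$\lambda$. The variance of $F_{k,l}$ is at most $Cl^22^{-k}$. Hence, by
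Chebyshev's inequality and the Borel--Cantelli lemma,
\begin{equation}\label{eq:conc}
\max_{l\le k}|F_{k,l}-f(l)|\longrightarrow0\quad\text{almost surely}.
\end{equation}

Let $k$ run through the powers of $2$. The variables
$(F_k+F_{k,k}-F_{2k})/2k$ are non-negative, and their means
$f(k)/k-f(2k)/2k$ have a finite sum. So they tend to $0$ almost surely.
With \eqref{eq:conc} this gives
\[ \frac{F_{2k}}{2k}=\frac12\,\frac{F_k}{k}+\frac\lambda2+o(1), \]
and so $F_k/k\to\lambda$ along the powers of $2$. For $k\le j\le2k$,
\eqref{eq:sub} gives
\[ F_{2k}-F_{j,2k-j}\le F_j\le F_k+F_{k,j-k}, \]
and both bounds are $\lambda j+o(k)$ by \eqref{eq:conc}. Thus
$F_j/j\to\lambda$ almost surely. The sequence is bounded in $L^2$, so it
also converges in $L^1$. We take $\kappa(\Sigma)=\lambda/\log2$.
\end{proof}

To pass to random walks we use Zaitsev's multidimensional form
\cite{Zaitsev} of the Koml\'os--Major--Tusn\'ady theorem. It implies that a
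walk $S$ with bounded steps of mean zero and covariance $\Sigma$ can be
coupled with $B$ so that
\begin{equation}\label{eq:KMT}
\P\Bigl(\max_{j\le n}|S_j-B_j|>C\log n+x\Bigr)\le Ce^{-cx}
\quad\text{for all $x\ge0$}.
\end{equation}

\begin{proposition}\label{prop:walk}
Let $S$ be a symmetric random walk on $\Z^d$ with bounded steps and
non-singular covariance $\Sigma$. Then
$\Fill(S_0,\ldots,S_n)/(n\log n)\to\kappa(\Sigma)$ in $L^1$. The same holds
along even $n$ for the walk conditioned on $S_n=0$.
\end{proposition}

\begin{proof}
Let $e(m)=\E\Fill(S_0,\ldots,S_m)$. Applying Lemma~\ref{lem:glue}(i) with a
triangle as the coarse polygon gives
$e(m)\le e(\lfloor m/2\rfloor)+e(\lceil m/2\rceil)+Cm$. Hence
\begin{equation}\label{eq:upper}
e(m)\le Cm\log 2m.
\end{equation}
Let $N=2^k$ be the largest power of $2$ not exceeding $n/\log^2n$, and put
$n_i=\lfloor in/N\rfloor$. By Lemma~\ref{lem:glue}(i) and \eqref{eq:upper},
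replacing the walk by $(S_{n_0},\ldots,S_{n_N})$ changes the filling area
by $O(n\log\log n)$ in $L^1$.

By \eqref{eq:KMT}, $\Delta=\max_i|S_{n_i}-B_{in/N}|$ is $O(\log n)$ in
$L^2$. The perimeter of $(B_{in/N}:0\le i\le N)$ is $O(\sqrt{nN})$ in
$L^2$. By Lemma~\ref{lem:glue}(ii), passing to this Brownian polygon
therefore makes a further change of $O(n)$ in $L^1$. Its filling area has
the law of $nF_k$, and $\log N\sim\log n$. The first assertion now follows
from Proposition~\ref{prop:BM}.

For the second, the local limit theorem gives
$\max_x\P(S_m=x)\le Cm^{-d/2}$, and $\P(S_n=0)\ge cn^{-d/2}$ for even $n$.
Fix $\theta\in(0,\frac12)$ and let $m=\lfloor\theta n\rfloor$. After
conditioning, the first $n-m$ steps have density at most $C\theta^{-d/2}$
with respect to their unconditioned law, and the last $m$ steps have
density at most $C$. Therefore
$\Fill(S_0,\ldots,S_{n-m})/(n\log n)$ tends to $(1-\theta)\kappa(\Sigma)$
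in $L^1$. By Lemma~\ref{lem:glue}(i) and \eqref{eq:upper}, it differs from
$\Fill(S_0,\ldots,S_n)/(n\log n)$ by at most $C\theta$ in $L^1$. Now let
$\theta\to0$.
\end{proof}

Projection onto the first two coordinates does not increase area, and
$\P(S_n=0)\ge cn^{-d/2}$ is much larger than $\exp(-n^{1/2})$. So
Theorem~\ref{thm:key}, applied to the projected walk, shows that the limit
in Proposition~\ref{prop:walk} is positive when $d\ge2$. Put
$\kappa_d=\kappa(I)$. Simple random walk has covariance $I/d$, and
$\kappa(I/d)=\kappa_d/d$ by scaling. In view of
Proposition~\ref{prop:words}, this reduces Theorems~\ref{thm:BM}
and~\ref{thm:Zd} to Theorem~\ref{thm:key}.

\begin{remark}
In the plane $\kappa(\Sigma)=\kappa_2\sqrt{\det\Sigma}$, so a single
constant governs all these walks. For standard Brownian motion
$f(1)=\frac14\binom d2$, and hence
$\binom d2\kappa_2\le\kappa_d\le\binom d2/(4\log2)$. The arguments of this
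section apply unchanged to the Euclidean area of discs in $\R^d$, which is
comparable to the area used here; only the limiting constant changes.
\end{remark}

\section{Level lines and matchings}

This section is deterministic. Let $S_t=(X_t,Y_t)$, $0\le t\le n$, be a
polygonal path in the plane with $S_0=S_n=0$, and let $u:D\to\R^2$ be a
spanning disc. After attaching a collar we may identify $\partial D$ with
$[0,n]$, its ends joined, in such a way that $u=S$ on $\partial D$. We
shall use the fact that two disjoint paths in $D$ cannot join interlaced
pairs of boundary points.

Call $a\in\R$ \emph{regular} if it is not the value of $u_1$ at a vertex.
The set $\{u_1=a\}$ is then a finite disjoint union of circles and arcs.
(These are the analogues of the corridors of a van Kampen diagram.) The
ends of the arcs are the times $t$ with $X_t=a$. Since $u_1>a$ along one
side of an arc and $u_1<a$ along the other, $X$ is increasing at one of its
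ends and decreasing at the other.

\begin{definition}
The two ends $s,t$ of such an arc form a \emph{link} at level $a$. Its
\emph{span} is $|s-t|$. For an interval $J\subset(0,\infty)$ we put
\[ \cost_u(J)=\int_{\R}\sum|Y_s-Y_t|\,da, \]
where the sum is over the links $\{s,t\}$ at level $a$ with span in $J$.
\end{definition}

\begin{lemma}\label{lem:coarea}
If $J_1,\ldots,J_m$ are disjoint then
$\sum_j\cost_u(J_j)\le\area(u)$.
\end{lemma}

\begin{proof}
Applying Fubini's theorem to the image of each triangle gives
\[ \area(u)=\int_{\R}\Bigl(\int_{\{u_1=a\}}|du_2|\Bigr)da. \]
An arc with ends $s,t$ contributes at least $|Y_s-Y_t|$ to the inner
integral.
\end{proof}

To find links of a given span we look at $X$ on a coarser scale.

\begin{definition}\label{def:word}
Let $r>0$. For a continuous planar path $(X,Y)$ started at $0$, put $T_0=0$
and
\[ T_i=\inf\{t>T_{i-1}:|X_t-X_{T_{i-1}}|=r\},\qquad
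\epsilon_i=\frac{X_{T_i}-X_{T_{i-1}}}{r}\in\{+1,-1\}. \]
Let $L$ be the largest $i$ with $T_i\le n$. We call
$\epsilon_1\ldots\epsilon_L$ the \emph{word at scale $r$}. A level $a$ is
\emph{beyond} $X_{T_i}$ if $\epsilon_i(a-X_{T_i})>0$.
\end{definition}

\begin{definition}
A \emph{matching} of a word $\epsilon_1\ldots\epsilon_\ell$ is a partition
of $\{1,\ldots,\ell\}$ into pairs, no two of them interlaced, such that
$\epsilon_i=-\epsilon_j$ for each pair $\{i,j\}$. An index $i$ is a
\emph{hairpin} if it is paired with $i+1$.
\end{definition}

For example, the matching drawn below has hairpins $2$, $4$ and $7$.

\bigskip\medskip
\[ \xymatrix@C=10pt{
{+}\ar@{-}@/^26pt/[rrrrr] & {+}\ar@{-}@/^10pt/[r] & {-} &
{+}\ar@{-}@/^10pt/[r] & {-} & {-} & {-}\ar@{-}@/^10pt/[r] & {+} } \]
\begin{center}
{\sc Figure 1.} The matching $(16)(23)(45)(78)$.
\end{center}
\medskip

\begin{proposition}\label{prop:match}
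For each $r>0$, the word at scale $r$ has a matching with the following
property. If $i$ is a hairpin and $a$ is a regular level beyond $X_{T_i}$,
then every link at level $a$ with one end in $(T_i,T_{i+1})$ has both ends
there.
\end{proposition}

\begin{proof}
The set $\{t:X_t\notin r\Z\}$ is a finite union of disjoint open intervals.
For $1\le i\le L$, let $I_i$ be the one that ends at $T_i$. The increment
of $X$ over $I_i$ is $r\epsilon_i$, and its increment over each of the
remaining intervals is zero.

Each interval lies in a connected component of the relatively open set
$\{u_1\notin r\Z\}\subset D$. Put $i$ and $j$ in the same class if $I_i$
and $I_j$ lie in the same component. The components are disjoint and path
connected, so a pair from one class is never interlaced with a pair from
another.

We claim that each class has as many letters $+1$ as $-1$. Subdivide $D$ so
that $\{u_1\in r\Z\}$ is a subcomplex, and fix a component $U$. Add up the
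integrals of $du_1$ around the triangles whose interiors lie in $U$. Each
integral is zero. Interior edges that meet $U$ occur twice, with opposite
orientations, and $u_1$ is constant on the edges that do not meet $U$. What
remains is the total increment of $X$ over $U\cap\partial D$. This
increment is therefore zero, which proves the claim.

Within each class, pair two opposite letters that are adjacent in the
class, remove them, and repeat. The result is a matching of the whole word.

Suppose that $i$ is a hairpin. Choose $s\in I_i$ and $t\in I_{i+1}$, and
join them by a path in their common component. On this path $u_1$ lies
between $X_{T_{i-1}}$ and $X_{T_i}$. An arc at a level $a$ beyond $X_{T_i}$
is disjoint from the path, so it has both ends or neither in $(s,t)$.
Finally, $X\ne a$ on $[s,T_i]$ and on $[t,T_{i+1}]$.
\end{proof}

At a hairpin we can use the winding number of a short piece of the path,
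with no risk that other parts of the path cancel it. The next definition
says what is needed of this piece. It does not involve $u$.

\begin{definition}\label{def:good}
Let $0<\eta<1$. An index $i$ is \emph{$\eta$-good at scale $r$} if either
$\epsilon_i=\epsilon_{i+1}$, or else $T_{i+1}-T_{i-1}\le r^2/\eta$ and
there is a closed square $Q\subset\R^2$, of area at least $\eta r^2$, such
that
\begin{itemize}
\item[(a)] the first coordinate of every point of $Q$ is beyond $X_{T_i}$;
\item[(b)] $Q$ meets no segment $[S_s,S_t]$ with
$s,t\in[T_{i-1},T_{i+1}]$ and $|s-t|\le\eta r^2$;
\item[(c)] the path $S|_{[T_{i-1},T_{i+1}]}$, closed up by a segment, has
non-zero winding number about the points of $Q$.
\end{itemize}
\end{definition}

\begin{corollary}\label{cor:cost}
If every matching of the word at scale $r$ has at least $h$ hairpins that
are $\eta$-good, then every spanning disc $u$ satisfies
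\[ \cost_u\bigl((\eta r^2,\,r^2/\eta]\bigr)\ge h\eta r^2. \]
\end{corollary}

\begin{proof}
Take the matching given by Proposition~\ref{prop:match}. Let $i$ be a good
hairpin. Then $\epsilon_i\ne\epsilon_{i+1}$, so it has a square $Q$. Let
$(a,b)\in Q$ with $a$ regular.

The closing segment in (c) is vertical, at level $X_{T_{i-1}}$. So the loop
in (c) meets the line $x=a$ only at times in $(T_i,T_{i+1})$. These times
are linked in pairs, and the two members of a pair cross the line in
opposite directions. Up to sign, the winding number about $(a,b)$ is the
signed number of crossings above this point. As it is not zero, some link
$\{s,t\}$ has $Y_s<b<Y_t$. Then $(a,b)\in[S_s,S_t]$, so by (b) the span of
the link exceeds $\eta r^2$. The span is at most $r^2/\eta$.

Thus the segments $[S_s,S_t]$ of such links cover the slice of $Q$ at level
$a$. Integrating over $a$, we see that links with both ends in
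$(T_i,T_{i+1})$ contribute at least the area of $Q$ to the cost. These time
intervals are disjoint for different $i$.
\end{proof}

To prove Theorem~\ref{thm:key} it remains to show that a random walk has
many good hairpins, whichever matching is chosen.

\section{Proof of Theorem~\ref{thm:key}}

\subsection{}
We start with the continuous model. Let $B$ be a planar Brownian motion
with the same covariance as $S$, and apply Definition~\ref{def:word} to $B$
with $r=1$.

\begin{lemma}\label{lem:wind}
Almost surely on the event $\epsilon_1\ne\epsilon_2$, the path
$B|_{[0,T_2]}$, closed up by a segment, has non-zero winding number about
some point that is not on the loop and whose first coordinate is beyond
$X_{T_1}$.
\end{lemma}

\begin{proof}
We measure angles using the inner product for which $B$ is standard.
Spitzer's theorem \cite{Spitzer} states that the angle swept out up to time
$t$ about a point other than the starting point, divided by
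$\frac12\log t$, converges in law to a Cauchy variable.

Fix rationals $0<q<q'$ and put $z_m=B_q+(1/m,0)$. The paths running
forwards and backwards from time $q$, translated by $-B_q$, are independent
Brownian motions. Since points are polar, almost surely $B$ visits no
$z_m$, and does not visit $B_q$ at any time $t\ge q'$. By scaling and
Spitzer's theorem, the angle swept out by $B|_{[0,q']}$ about $z_m$, divided
by $\log m$, converges in law to a sum of two independent Cauchy variables.
So these angles almost surely form an unbounded sequence. We may assume
that all this holds for every pair $q,q'$.

Almost surely we can choose $q<q'<T_2$ with $X_q$ beyond $X_{T_1}$. The
rest of the loop consists of $B|_{[q',T_2]}$ and a segment of the line
$x=0$. It avoids $B_q$, so the angle that it sweeps out about $z_m$ stays
bounded as $m\to\infty$. The winding numbers of the whole loop about the
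points $z_m$ are therefore unbounded, and a suitable large $m$ gives the
required point.
\end{proof}

\subsection{}
We return to the walk $S$, which we run for all time, without conditioning,
and interpolate linearly. Let $r$ be a positive integer. Each
$\lceil T_i\rceil$ is a finite stopping time; let $\FF_i$ be its
$\sigma$-field. Then $\epsilon_i$ is $\FF_i$-measurable, and the event that
$i$ is good is $\FF_{i+1}$-measurable.

\begin{lemma}\label{lem:cond}
There are $\eta\in(0,1)$ and $r_0$ such that, for all $r\ge r_0$ and
$i\ge1$,
\[ \tfrac13\le\P(\epsilon_i=1\mid\FF_{i-1})\le\tfrac23,\qquad
\P(\text{$i$ is not $\eta$-good}\mid\FF_{i-1})\le2^{-1600}. \]
\end{lemma}

\begin{proof}
Give the continuous paths $[0,\infty)\to\R^2$ started at $0$ the topology
of locally uniform convergence. Let $G_\eta$ be the interior of the set of
paths for which the index $1$ is $\eta$-good at scale $1$. These sets
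increase as $\eta$ decreases. We claim that almost every Brownian path lies
in one of them.

Brownian motion crosses a level immediately after reaching it. Hence
$T_1,T_2,\epsilon_1,\epsilon_2$ are continuous at almost every path. This
settles the case $\epsilon_1=\epsilon_2$. In the other case, take a small
square $Q$ about the point given by Lemma~\ref{lem:wind}, satisfying (a)
and at positive distance from the loop. Conditions (a) and (c) then hold
for all nearby paths. If $\eta$ is small enough then so does (b), by
uniform continuity, and so do the bounds on $T_2$ and on the area of $Q$.
This proves the claim. We may therefore fix $\eta$ so that
$\P(B\notin G_\eta)<2^{-1600}$.

Given $\FF_{i-1}$, the walk after time $T_{i-1}$ consists of part of one
bounded step, followed by an independent copy of the walk. By Donsker's
theorem, the conditional law of
\[ t\longmapsto r^{-1}\bigl(S_{T_{i-1}+r^2t}-S_{T_{i-1}}\bigr) \]
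converges to that of $B$ as $r\to\infty$, uniformly in $i$ and in the past.
Since $G_\eta$ is open, and $\epsilon_1$ is almost surely continuous at
$B$, both assertions follow.
\end{proof}

We fix these values of $\eta$ and $r_0$, and assume from now on that
$r\ge r_0$.

\subsection{}
The next lemma is the combinatorial step. A matching determines half the
letters of a word from the other half, and there are too few matchings with
few hairpins to make up for this. (A similar first moment argument is used
for random words in free groups in \cite{GK}.)

\begin{lemma}\label{lem:hairpin}
The probability that $\epsilon_1\ldots\epsilon_\ell$ has a matching with at
most $\ell/200$ hairpins is at most $(9/10)^\ell$.
\end{lemma}

\begin{proof}
A non-interlaced pairing of $\{1,\ldots,\ell\}$ is determined by its word
of opening and closing brackets. This word begins with an opening bracket,
so it is determined by the positions at which the type of bracket changes.
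A change from opening to closing is a hairpin, and the two kinds of change
alternate. The number of pairings with at most $\ell/200$ hairpins is
therefore at most
\[ \sum_{j\le\ell/100}\binom\ell j\le
100^{\ell/100}\Bigl(1+\frac1{100}\Bigr)^\ell\le
\Bigl(\frac{11}{10}\Bigr)^\ell. \]
For a given pairing to be a matching of the word, each of the $\ell/2$
letters at closing brackets must take a value determined by an earlier
letter. By Lemma~\ref{lem:cond} this has probability at most
$(2/3)^{\ell/2}$. Finally, $\frac{11}{10}\sqrt{2/3}<\frac9{10}$.
\end{proof}

\begin{corollary}\label{cor:scale}
There is $c_1>0$ such that, for $r_0\le r\le\sqrt n$, the following holds
outside an event of probability at most $C\exp(-cn/r^2)$. Every matching of
the word at scale $r$ has at least $c_1n/r^2$ hairpins that are
$\eta$-good.
\end{corollary}

\begin{proof}
We first bound $L$ from below. Consider $\lfloor n/r^2\rfloor$ consecutive
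blocks of $r^2$ steps. By the central limit theorem, after increasing $r_0$
if necessary, the increment of $X$ over a block is at least $2r$ with
probability bounded away from zero. Every such block $(s,t]$ contains one
of the times $T_i$. The blocks are independent, so for some $c_0>0$
\[ \P(L<c_0n/r^2)\le C\exp(-cn/r^2). \]

Next, suppose that at least $\ell/400$ of the indices $1,\ldots,\ell$ are
not good. Then at least $\ell/800$ of these have the same parity. By
Lemma~\ref{lem:cond} and successive conditioning, the probability that $m$
given indices of the same parity all fail to be good is at most
$2^{-1600m}$. Summing over at most $2^\ell$ sets of indices, we find that
our supposition has probability at most $2^\ell2^{-2\ell}=2^{-\ell}$.

Now sum this bound, and that of Lemma~\ref{lem:hairpin}, over all
$\ell\ge c_0n/r^2$. Outside an event of the stated probability, we have
$L\ge c_0n/r^2$, every matching has more than $L/200$ hairpins, and fewer
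than $L/400$ of these fail to be good. Take $c_1=c_0/400$.
\end{proof}

\subsection{}
It remains to add the contributions of different scales. Fix an integer
$R>1/\eta$, and let $r$ run through the powers of $R$ between $r_0$ and
$n^{(1-\beta)/4}$. For large $n$ the number of these scales is of order
$\log n$, and the intervals $(\eta r^2,r^2/\eta]$ are disjoint. The
exceptional events of Corollary~\ref{cor:scale} have total probability at
most
\[ C(\log n)\exp\bigl(-cn^{(1+\beta)/2}\bigr)\le\exp(-n^\beta). \]
Suppose that none of them occurs and that $S_n=0$. By
Lemma~\ref{lem:coarea} and Corollary~\ref{cor:cost}, every spanning disc
satisfies
\[ \area(u)\ge\sum_r\cost_u\bigl((\eta r^2,r^2/\eta]\bigr)
\ge\sum_r c_1\eta n\ge c\,n\log n. \]
Theorem~\ref{thm:key} follows on halving $c$, and with it
Theorems~\ref{thm:BM} and~\ref{thm:Zd}.

\section{Proof of Theorem~\ref{thm:nil}}

\subsection{}
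Let $|g|$ be the length of a shortest word for $g\in\Gamma$, and let
$p_m(g)$ be the probability that a uniformly chosen word of length $m$
represents $g$. Let $\Gamma_0$ be the subgroup, of index at most $2$,
represented by words of even length. Since $\Gamma$ is nilpotent, there is
an integer $\nu$ such that every ball of radius $\rho\ge1$ contains between
$c\rho^\nu$ and $C\rho^\nu$ elements of $\Gamma_0$.

We use the Gaussian estimates of Hebisch and Saloff-Coste \cite{HSC},
applied to the two-step walk on $\Gamma_0$. They give
\begin{equation}\label{eq:heatup}
p_m(g)\le Cm^{-\nu/2}\exp(-c|g|^2/m)
\end{equation}
for all $m\ge1$ and all $g$. They also give, for all large even $m$,
\begin{equation}\label{eq:heatlow}
p_m(g)\ge cm^{-\nu/2}\quad\text{if $g\in\Gamma_0$ and $|g|\le4\sqrt m$}.
\end{equation}

A finitely generated nilpotent group whose abelianisation has rank at most
one is virtually cyclic. So there is a surjective homomorphism
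$\phi:\Gamma\to\Z^2$. The image under $\phi$ of a uniformly chosen word is
a walk to which Theorem~\ref{thm:key} applies. The word is a loop with
probability at least $cn^{-\nu/2}$. Hence
\[ \P\bigl(\Fill(\phi(w_n))\le c\,n\log n\bigr)\le
Cn^{\nu/2}\exp(-n^{1/2}). \]
By Proposition~\ref{prop:words} this proves (i), and so also the lower
bound in (ii).

\subsection{}
Now assume that $\delta(n)\asymp n^\alpha$ with $\alpha\ge2$. We recall
Young's argument \cite{Young} for the upper bounds, because we need its
intermediate step. For each $g$ fix a shortest word $\sigma(g)$. Let $A(m)$
be the mean area of $v\,\sigma(g)^{-1}$, where $v$ is a uniformly chosen
word of length $m$ and $g$ is the element it represents.

Cutting $v$ in half divides this loop into two loops of the same kind and a
geodesic triangle. By \eqref{eq:heatup} the triangle has mean area at most
$Cm^{\alpha/2}$. Thus
$A(m)\le A(\lfloor m/2\rfloor)+A(\lceil m/2\rceil)+Cm^{\alpha/2}$, and so
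\begin{equation}\label{eq:young}
A(m)\le\begin{cases}Cm\log2m&\text{if $\alpha=2$},\\
Cm^{\alpha/2}&\text{if $\alpha>2$}.\end{cases}
\end{equation}
By \eqref{eq:heatup} and \eqref{eq:heatlow}, the first half of $w_n$ has
bounded density with respect to a uniformly chosen word. The same is true
of the inverse of the second half. Hence $\avg(n)\le CA(n/2)$, which gives
the upper bounds in (ii) and (iii).

\subsection{}
For the lower bound in (iii) we fill a worst-case loop using random loops.
Let $n$ be large and even. Choose a loop $w$ of length at most $\sqrt n$
with $\Area(w)\ge c_2n^{\alpha/2}$, where $c_2>0$ is independent of $n$.
Let $k\ge4$ be a constant, to be fixed below, and put
$\rho=\lceil\sqrt n/k\rceil$. Choose $m\equiv n\pmod4$ with
$\rho^2\le m<\rho^2+4$, and put $l=(n-m)/2$. Then $l$ and $m$ are even and
$l\ge n/4$.

Write $w=v_1\ldots v_k$, where each $v_i$ has length at most $\rho$. We
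read indices modulo $k$. Choose $g_1,\ldots,g_k$ independently, with $g_i$
uniform among the elements of $\Gamma_0$ within distance $\rho$ of
$v_1\ldots v_i$. Let $z_i$ be a shortest word for
$(v_1\ldots v_i)^{-1}g_i$. Note that
\[ |g_i|\le4\sqrt l,\qquad |g_{i-1}^{-1}g_i|\le3\rho\le4\sqrt m, \]
so that \eqref{eq:heatlow} applies to these elements. Given the $g_i$,
choose independently and uniformly a word $a_i$ of length $l$ representing
$g_i$, and a word $b_i$ of length $m$ representing $g_{i-1}^{-1}g_i$.

In the free group, the product of the words $z_{i-1}^{-1}v_iz_i$ is
conjugate to $w$. The product of the words $a_{i-1}b_ia_i^{-1}$ is
conjugate to $b_1\ldots b_k$. Therefore
\begin{equation}\label{eq:wheel}
\Area(w)\le\sum_{i=1}^k\Area\bigl(b_i^{-1}z_{i-1}^{-1}v_iz_i\bigr)
+\sum_{i=1}^k\Area\bigl(a_{i-1}b_ia_i^{-1}\bigr).
\end{equation}

Each possible value $g$ of $g_{i-1}^{-1}g_i$ has probability at most
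$C\rho^{-\nu}\le Cp_m(g)$. So $b_i$ has density at most $C$ with respect to
a uniformly chosen word of length $m$. By \eqref{eq:young}, each term of
the first sum in \eqref{eq:wheel} has mean at most
$CA(m)+\delta(6\rho)\le C\rho^\alpha$. Here $C$ does not depend on $k$.

Each word $a_{i-1}b_ia_i^{-1}$ is a loop of length $n$, and it determines
$g_{i-1}$ and $g_i$. Suppose there are $M$ letters. Then the probability of
any one of its possible values is at most
\[ \frac{C\rho^{-2\nu}M^{-n}}
{p_l(g_{i-1})\,p_m(g_{i-1}^{-1}g_i)\,p_l(g_i)}
\le C_k\,n^{\nu/2}M^{-n}, \]
where $C_k$ depends on $k$ but not on $n$. By \eqref{eq:heatup}, $w_n$
takes each of its values with probability at least $c\,n^{\nu/2}M^{-n}$.
So, after enlarging $C_k$, each term of the second sum has mean at most
$C_k\avg(n)$.

Taking expectations in \eqref{eq:wheel}, we obtain
\[ c_2n^{\alpha/2}\le Ck^{1-\alpha}n^{\alpha/2}+kC_k\avg(n) \]
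for all large $n$. Fixing $k$ so that $Ck^{1-\alpha}\le c_2/2$ gives
$\avg(n)\ge c\,n^{\alpha/2}$, as required.

\section{Appendix: Proof of Proposition~\ref{prop:words}}

For convenience, here is the statement again.

\begin{restated}
If $w$ is a loop in $\Z^d$ then $\Area(w)=\Fill(w)$. If $\Gamma$ is
finitely presented and $\phi:\Gamma\to\Z^d$ is a homomorphism, then
$\Fill(\phi(w))\le C\Area(w)$ for all loops $w$ in $\Gamma$.
\end{restated}

\begin{proof}
By Lemma~\ref{lem:glue}(i), inserting or deleting a subword $xx^{-1}$ does
not change $\Fill(\phi(w))$. Deleting a relator $v$, or its inverse,
changes it by at most $\Fill(\phi(v))$. This proves the second assertion,
with $C$ the largest of the numbers $\Fill(\phi(v))$. The relators of
$\Z^d$ bound unit squares, so in that case $\Fill(w)\le\Area(w)$.

Conversely, let $u:D\to\R^d$ span a loop $w$ in $\Z^d$. For
$\xi\in(0,1)^d$, consider the $d$ sets $\{u_i\in\xi_i+\Z\}$. For almost
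every $\xi$, each of them is a finite disjoint union of arcs and circles,
any two meet transversally at finitely many points interior to triangles,
and no three meet. Let $N(\xi)$ be the total number of meeting points. The
change of variables formula for the maps $(u_i,u_j)$ gives
\[ \int_{(0,1)^d}N(\xi)\,d\xi=\sum_{i<j}\int_D|du_i\wedge du_j|=\area(u). \]
We may therefore fix such a $\xi$ with $N(\xi)\le\area(u)$.

Along a path in general position in $D$, write down $x_i$ whenever $u_i$
increases through a value in $\xi_i+\Z$, and $x_i^{-1}$ whenever it
decreases through one. A homotopy that avoids the meeting points changes
this word only by inserting and deleting cancelling pairs of letters. The
boundary of $D$ spells $w$. A small circle about a meeting point spells a
conjugate of some $[x_i,x_j]^{\pm1}$. In the punctured disc, the boundary
is homotopic to a product of conjugates of these circles, one for each
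puncture. Hence $\Area(w)\le N(\xi)\le\area(u)$.
\end{proof}

\end{document}
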